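# Heat cascades with disjoint control and coupling regions: a counterexample, and the role of edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two heat equations coupled by a coefficient $a(x)$, with one control acting on a set where $a$ vanishes. In dimension one, every nontrivial smooth $a\ge0$ gives null controllability in every time. We show that this is false in general: on a convex domain of $\mathbb R^{29}$ there is such a coupling for which the system is null controllable in no time. In the other direction, we prove null controllability in every time and every dimension $d\geq 2$, with no geometric control condition and no sign condition, as soon as $a$ has an edge accessible from the control region. This covers the indicator function of any convex polytope inside the domain. It also gives exact insensitizing controls, in the sense of Lions, for disjoint control and observation regions.

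## 1. The problem and the results

Let $\Omega\subset\mathbb R^d$ be a bounded domain, $\omega\subset\Omega$ a nonempty open set, and $a\in L^\infty(\Omega;\mathbb R)$. With Dirichlet boundary conditions, consider
$$\partial_tu_1-\Delta u_1=a\,u_2,\qquad \partial_tu_2-\Delta u_2=\mathbf 1_\omega h. \tag{1}$$
After time reversal, the adjoint system is
$$\partial_t\phi-\Delta\phi=0,\qquad \partial_t\psi-\Delta\psi=a\phi. \tag{2}$$
System (1) is null controllable in time $T$ if and only if the solutions of (2) satisfy
$$\|\phi(T)\|_{L^2(\Omega)}+\|\psi(T)\|_{L^2(\Omega)}\le C_T\|\psi\|_{L^2((0,T)\times\omega)}. \tag{3}$$
It is approximately controllable if and only if the right side vanishes only for the zero solution [1, Proposition 2.1].

Ammar Khodja, Chouly and Duprez [1] give rank conditions for controlling parabolic systems whose coefficients do not depend on $x$, and ask what happens when they do. System (1), which they discuss in their introduction, is the basic case of this question.

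### Previous results

* If $|a|\ge c>0$ on an open subset of $\omega$, with constant sign there, then (1) is null controllable in every time (de Teresa [2], González-Burgos and de Teresa [3]).
* For $a=\mathbf 1_O$, approximate controllability holds for arbitrary nonempty open sets $O$ and $\omega$ (Kavian and de Teresa [4]).
* For $a\geq0$ and disjoint regions, null controllability holds in dimension one (Rosier and de Teresa [5]). It holds in any dimension if the control region and the coupling region both satisfy the geometric control condition for waves (Alabau-Boussouira and Léautaud [6] for symmetric couplings, Alabau-Boussouira [7] for cascades).
* In dimension one, couplings that change sign can destroy approximate controllability [8] or create a minimal control time [9]. See [10] for recent refinements.

The scalar heat equation needs no geometric condition, and neither does [4]. This leaves a natural question, which to my knowledge has been open: *is (1) null controllable whenever $a\geq0$ and $a\ge c>0$ on some open set?* The answer is no.

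**Theorem A.** *Let $D$ be the unit disc, $(\beta_1,\beta_2,\beta_3)=(1,2^{1/3},4^{1/3})$, and*
$$Y=\prod_{l=1}^3(0,\pi\beta_l^{-1/2})^9,\qquad \Omega=D\times Y\subset\mathbb R^{29}.$$
*Let $0<r_0<r_1<1$ and $\omega=\{|x|<r_0\}\times Y$. There is $a\in C^\infty(\overline\Omega)$, strictly positive where $r_0<|x|<r_1$ and zero elsewhere, such that (1) is approximately controllable in every time and null controllable in no time.*

Here the coupling region even touches $\omega$. The proof shows that such couplings are residual in a natural class. It also gives examples in every dimension $d\ge29$, and examples on smooth domains for operators $\operatorname{div}(A\nabla)$ with analytic coefficients (Section 2.5).

The second result replaces the geometric control condition by a local property of $a$.

**Definition.** The function $a$ has an *edge* at $x_0\in\Omega$ if $a=\alpha\mathbf 1_W$ on a neighbourhood $\mathcal V$ of $x_0$, where:

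* $\alpha$ is real analytic and $\alpha(x_0)\ne0$;
* $W$ is $\{\rho_1>0\}\cap\{\rho_2>0\}$ or $\{\rho_1<0\}\cup\{\rho_2<0\}$, for real analytic functions $\rho_1,\rho_2$ vanishing at $x_0$ with independent differentials.

The edge is *accessible from $\omega$* if $a$ vanishes on a connected open set $G\subset\Omega$ that meets $\omega$ and contains $\mathcal V\setminus\overline W$.

**Theorem B.** *Let $d\ge2$, and let $\Omega$ be of class $C^2$ or convex. If $a\in L^\infty(\Omega)$ has an edge accessible from $\omega$, then (1) is null controllable in every time. For $T\le1$, (3) holds with $C_T=Ce^{C/T^4}$.*

For example, one may take $a=\mathbf 1_O$, where $O\Subset\Omega$ is any open convex polytope and $\omega$ is any nonempty open set disjoint from $O$. Both sets may be arbitrarily small.

The same proof applies to Lions' insensitizing problem. Let $u_\sigma$ be the Dirichlet solution of $\partial_tu-\Delta u=f+\mathbf 1_\omega h$ with $u(0)=\sigma\phi_0$. The control $h$ is *insensitizing* for $O$ if
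$$\frac{d}{d\sigma}\Big|_{\sigma=0}\int_0^T\!\!\int_O u_\sigma^2=0\qquad\text{for all }\phi_0\in L^2(\Omega).$$
Such controls were obtained in [2] when $O\cap\omega\neq\emptyset$. For disjoint sets, [4] gives approximate insensitization; see also the discussion in [11].

**Corollary C.** *Let $\Omega$ be as in Theorem B, let $T>0$, and suppose $\mathbf 1_O$ has an edge accessible from $\omega$. There is $C>0$ such that an insensitizing control $h\in L^2((0,T)\times\omega)$ exists whenever $e^{C/t^4}f\in L^2((0,T)\times\Omega)$.*

I do not claim that the dimension 29 is optimal. For general nonnegative couplings, the question remains open in low dimensions, in particular for $d=2,3$.

## 2. Proof of Theorem A

We perturb a given coupling so that a large family of modes is seen from $\omega$ only through the values of one entire function at their eigenvalues. A divided difference of these modes is then almost invisible.

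Rescale $Y$ to $(0,\pi)^{27}$, regarded as a subset of $\mathbb T^{27}=(\mathbb R/2\pi\mathbb Z)^{27}$. Then $\Delta=\Delta_x+\Delta_\beta$, where
$$-\Delta_\beta e^{i\xi\cdot y}=\lambda_\xi e^{i\xi\cdot y},\qquad \lambda_\xi=\sum_{l=1}^3\beta_l|\xi^l|^2,\qquad \xi=(\xi^1,\xi^2,\xi^3)\in(\mathbb Z^9)^3 .$$
Use polar coordinates $(r,\theta)$ on $D$.

Let $\mathcal C$ be the set of nonnegative $a(r,y)\in C^\infty([0,1]\times\mathbb T^{27})$ that are even in each $y_i$ and vanish for $r\notin[r_0,r_1]$. It is a complete metric space for the $C^\infty$ topology.

Put $\gamma=11/10$. We call $g$ *Gevrey* if $|g^{(l)}|\le AK^l\,l!^\gamma$ for some $A,K$ and all $l$. Call $a\in\mathcal C$ *prepared* if
$$a=\sum_{|\eta|_\infty\le H}a_\eta(r)e^{i\eta\cdot y}$$
for some integer $H\geq1$, and there is a nondegenerate compact interval $I\subset(r_0,r_1)$ such that:

* $a>0$ on $I\times\mathbb T^{27}$;
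* each $a_\eta$ with $\eta\ne0$ is Gevrey and supported in $I$.

Prepared couplings are dense in $\mathcal C$. Indeed, first compress the support slightly in $r$. Then convolve with a Fejér kernel in $y$ and with a nonnegative compactly supported Gevrey mollifier in $r$. Finally add a small radial bump that is positive on an interval $I$ containing the resulting radial support.

**Proposition 1.** *Let $a$ be prepared and $T>0$. For large integers $R$ there are $a^R\in\mathcal C$, and solutions $(\phi,\psi)$ of (2) with coupling $a^R$, such that*
$$a^R\to a\ \text{ in }C^\infty,\qquad \frac{\|\psi\|_{L^2((0,T)\times\omega)}}{\|\phi(T)\|_{L^2(\Omega)}}\to0\qquad(R\to\infty).$$

Complex solutions are allowed, since (3) extends to them. In the proof, constants $c,C>0$ never depend on $R$.

### 2.1. The frequencies

The ball of radius $R$ contains at least $cR^9$ points of $\mathbb Z^9$. Hence, for some integer $m\le R^2$, the full lattice sphere
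$$Z=\{\zeta\in\mathbb Z^9:|\zeta|^2=m\}$$
has at least $cR^7$ points. Put $B=10R$ and define $p\in\mathbb Z^9$ by
$$p\cdot\delta=10R^2\Big(\sum_{i=1}^8B^{i-1}\delta_i+B^8\sum_{i=1}^9(H+1)^i\delta_i\Big). \tag{4}$$
Each coordinate of $p$ lies between $cR^{10}$ and $CR^{10}$.

For $\delta\in\mathbb Z^9$ with $|\delta|\le4R$, the first sum in (4) has modulus less than $B^8$, and it vanishes only if $\delta_1=\dots=\delta_8=0$. Therefore
$$|p\cdot\delta|\ge10R^2\qquad\text{for }\delta\in\mathbb Z^9,\ 0<|\delta|\le4R. \tag{5}$$

Set
$$S=(p+Z)^3,\qquad N=|S|\ge cR^{21},\qquad \Lambda=\{\eta\in\mathbb Z^{27}\setminus\{0\}:|\eta^l|\le2R\ \text{for all }l\}.$$
For $\xi\in S$, all coordinates of $\xi$ are positive and $cR^{20}\le\lambda_\xi\le CR^{20}$. The set $\Lambda$ contains all differences of distinct points of $S$, and all nonzero frequencies of $a$.

For $\xi=(p+\zeta^l)_l\in S$, write
$$w(\xi,\eta):=\lambda_{\xi+\eta}-\lambda_\xi=w_\eta+\sum_l\beta_l\big(2\zeta^l\cdot\eta^l+|\eta^l|^2\big),\qquad w_\eta:=2\sum_l\beta_l\,p\cdot\eta^l. \tag{6}$$
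Let $[\eta]$ be the orbit of $\eta$ under sign changes of the coordinates. For $\eta\in\Lambda$, define the finite set
$$W_\eta=\{w(\xi,\eta'):\xi\in S,\ \eta'\in[\eta]\}\cup\{w_{\eta'}:\eta'\in[\eta]\}.$$
The next lemma shows in particular that $W_\eta$ is far smaller than $S$.

**Lemma 2.** *Let $\eta\in\Lambda$.*

1. *For $\xi\in S$ and $\eta'\in\Lambda\cup\{0\}$, we have $w(\xi,\eta)=w_{\eta'}$ if and only if $\eta'=\eta$ and $\xi+\eta\in S$. In particular, the $\lambda_\xi$, $\xi\in S$, are distinct.*
2. *We have $|W_\eta|\le CR^6$. The elements of $W_\eta$ satisfy $cR^{-22}\le|w|\le CR^{11}$ and are at least $cR^{-22}$ apart.*
3. *If $|\eta|_\infty\le H$, then $|W_\eta|\le CR^3$ and $|w|\ge cR^{10}$ on $W_\eta$.*

*Proof.* (1) The $\beta_l$ are rationally independent, so the equality means
$$2p\cdot(\eta'^l-\eta^l)=|\zeta^l+\eta^l|^2-|\zeta^l|^2\qquad(l=1,2,3).$$
The right side has modulus at most $8R^2$. By (5), equality holds exactly when $\eta'^l=\eta^l$ and $\zeta^l+\eta^l\in Z$.

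(2) Each of the three integers $2\zeta^l\cdot\eta^l+|\eta^l|^2$ takes $O(R^2)$ values, which gives the cardinality bound. By (1) and (5), $0\notin W_\eta$. The elements of $W_\eta$ and their differences lie in $\mathbb Z[2^{1/3}]$ and have coefficients $O(R^{11})$. A nonzero number of this form has field norm of modulus at least 1 and conjugates $O(R^{11})$. Its modulus is therefore at least $cR^{-22}$.

(3) Now the three integers are $O(R)$. Moreover, by (4),
$$w_\eta=20R^2B^8\sum_l\beta_lk_l+O(R^9),\qquad k_l=\sum_i(H+1)^i\eta^l_i .$$
The integers $k_l$ do not depend on $R$ and are not all zero. The same holds for each $\eta'\in[\eta]$. ∎

### 2.2. A whispering gallery mode

Let $n=\lfloor R^{13/2}\rfloor$, and let $j=j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_n$. We use three classical facts [12, Chapter XV]:
$$J_n(z)=\frac{(z/2)^n}{n!}\prod_k\Big(1-\frac{z^2}{j_k^2}\Big),\qquad \sum_kj_k^{-2}=\frac1{4(n+1)},\qquad \frac jn\to1 .$$
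Put $b(r)=J_n(jr)$ and
$$\mu(r)=\frac{rb'}b=n-\sum_k\frac{2j^2r^2}{j_k^2-j^2r^2},\qquad Lf=-\frac{(rb^2f')'}{rb^2}=-f''-\frac{1+2\mu}{r}f' .$$
For $f=f(t,r,y)$ we have
$$(\partial_t-\Delta)\big(e^{-j^2t+in\theta}\,b\,f\big)=e^{-j^2t+in\theta}\,b\,(\partial_t-\Delta_\beta+L)f. \tag{7}$$

Define
$$F_w(r)=\prod_k\Big(1+\frac{wr^2}{j_k^2-j^2r^2}\Big),\qquad v=\frac{\int_0^1a_0b^2r\,dr}{\int_0^1b^2r\,dr}.$$
The function $F_w(r)$ is entire in $w$, and even and holomorphic in $|r|<1$. By the product formula, $bF_w$ is the regular solution of Bessel's equation with $j^2$ replaced by $j^2-w$. Hence
$$(L+w)F_w=0,\qquad F_0=1,\qquad F_w(0)=1.$$

**Lemma 3.**

1. *$|F_w(r)|\le e^{C|w|/n}$ for complex $w$ and complex $|r|\le r_1$.*
2. *$0\le v\le Ce^{-cn}$.*
3. *If $|g^{(l)}|\le AK^l\,l!^\gamma$ on $I$ for all $l$, then for $k\ge1$,*
$$\|L^kg\|_{C^q(I)}\le A\big(Ck^\gamma(n+k^\gamma)\big)^k,\qquad C=C(K,q,I).$$

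*Proof.* (1) Use $|j_k^2-j^2r^2|\ge(1-r_1^2)j_k^2$ and the value of $\sum j_k^{-2}$. The same argument gives $|\mu|\le Cn$ for complex $|r|\le r_1$.

(2) Bessel's equation reads $r\mu'=n^2-j^2r^2-\mu^2$. Since $\mu$ is decreasing, $\mu^2\ge n^2-j^2r^2$. Fix $r_2\in(r_1,1)$. As $\mu(0)=n$ and $j/n\to1$, we get $\mu\ge cn$ on $[0,r_2]$. Thus $b$ increases there, and $b(r)\ge(r/r_1)^{cn}b(r_1)$ on $[r_1,r_2]$. Since $a_0$ vanishes for $r>r_1$, the bound follows.

(3) Let $M=2k+q$ and $\rho=C_0M^\gamma$, with $C_0$ large. For $i\le M$ put
$$\|g\|_i=\max_{l\le i}\rho^{-l}\sup_I|g^{(l)}|.$$
Then $\|g\|_M\le A$. By Cauchy's estimates, $\kappa=(1+2\mu)/r$ satisfies $|\kappa^{(l)}|\le nC^{l+1}l!$ on $I$. For any smooth $f$, Leibniz' rule gives
$$\|\kappa f\|_i\le Cn\sum_{l\ge0}(CM/\rho)^l\|f\|_i\le 2Cn\|f\|_i .$$
Hence $\|Lf\|_{i-2}\le(\rho^2+2Cn\rho)\|f\|_i$. Iterate $k$ times and use $\rho^q\le C^k$. ∎

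### 2.3. The perturbed coupling

Fix a real Gevrey function $\chi$, equal to 1 to the left of $I$ and to 0 to the right of $I$. For $\eta\in\Lambda$ put
$$\Pi_\eta(X)=\prod_{w\in W_\eta}(X+w),\qquad g_\eta=\frac{a_\eta}{\Pi_\eta(0)}+v\chi\sum_{\eta'\in[\eta]}\frac{F_{w_{\eta'}}}{w_{\eta'}\,\Pi_\eta'(-w_{\eta'})}, \tag{8}$$
where $a_\eta=0$ for $|\eta|_\infty>H$. Define
$$a^R=a_0+\sum_{\eta\in\Lambda}\big(\Pi_\eta(L)g_\eta\big)\,e^{i\eta\cdot y}.$$
The coefficients are real and depend only on $[\eta]$, so $a^R$ is real and even in each $y_i$. Since $\Pi_\eta(L)F_w=0$ for $w\in W_\eta$, we have $a^R=a$ for $r\notin I$.

We now show that $a^R\to a$ in $C^q$ for each fixed $q$.

*The first term of (8).* It occurs only for $|\eta|_\infty\le H$, where $P:=|W_\eta|\le CR^3$, so that $P^\gamma\le n$. By Lemmas 2(3) and 3(3), and the bound $\binom Pk\le(eP/k)^k$,
$$\Big\|\prod_{w\in W_\eta}\Big(1+\frac Lw\Big)a_\eta-a_\eta\Big\|_{C^q}\le C\sum_{k=1}^P\binom Pk\big(CR^{-10}nk^\gamma\big)^k\le C\sum_{k\ge1}\big(CP^\gamma nR^{-10}\big)^k .$$
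This tends to zero, because $P^\gamma nR^{-10}\le CR^{3.3+6.5-10}=CR^{-1/5}$.

*The second term of (8).* By Lemma 2(2), $\Pi_\eta$ has degree at most $CR^6$. Its coefficients and the reciprocals of the denominators in (8) are at most $R^{CR^6}$.

By Lemma 3(1) and Cauchy's estimates, $\chi F_{w_{\eta'}}$ satisfies the hypothesis of Lemma 3(3) with a fixed $K$ and with $A=Ce^{CR^{9/2}}$. There are $O(R^{27})$ frequencies $\eta$, each of size $O(R)$. Using Lemma 3(2), the total contribution to the $C^q$ norm is at most
$$\exp\big(-cR^{13/2}+CR^6\log R\big)\to0 .$$

Thus $a^R\to a$. Since $a>0$ on the compact set $I\times\mathbb T^{27}$, we have $a^R\in\mathcal C$ for large $R$.

### 2.4. An almost invisible solution

Define $f_0$ by
$$f_0(0)=0,\qquad f_0'(r)=-\frac1{rb^2}\int_0^r(a_0-v)\,b^2\rho\,d\rho .$$
Then $Lf_0=a_0-v$. By the choice of $v$, the integral vanishes to third order at $r=1$, so $f_0$ is smooth there. On $[0,r_0]$ we have
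$$f_0=v\,\partial_wF_w|_{w=0},$$
because both sides solve $Lf=-v$, are regular at 0 and vanish at 0.

For $\xi\in S$ and $\eta\in\Lambda$, let $\Pi_{\xi,\eta}$ be the polynomial $\Pi_\eta(X)/(X+w(\xi,\eta))$, and put $f_{\xi,\eta}=\Pi_{\xi,\eta}(L)g_\eta$. Then
$$(L+w(\xi,\eta))f_{\xi,\eta}=\Pi_\eta(L)g_\eta .$$
For $w\in W_\eta$, the number $\Pi_{\xi,\eta}(-w)$ equals $\Pi_\eta'(-w)$ if $w=w(\xi,\eta)$, and is zero otherwise. So, by Lemma 2(1), on $[0,r_0]$ we have
$$f_{\xi,\eta}=\begin{cases}v\,F_{w(\xi,\eta)}/w(\xi,\eta)&\text{if }\xi+\eta\in S,\\ 0&\text{otherwise.}\end{cases} \tag{9}$$

Now set
$$f^\xi=e^{i\xi\cdot y-\lambda_\xi t}\Big(vt+f_0+\sum_{\eta\in\Lambda}f_{\xi,\eta}\,e^{i\eta\cdot y}\Big)-v\sum_{\xi'\in S\setminus\{\xi\}}\frac{e^{i\xi'\cdot y-\lambda_{\xi'}t}}{\lambda_{\xi'}-\lambda_\xi}.$$
The last sum solves the homogeneous equation, so
$$(\partial_t-\Delta_\beta+L)f^\xi=a^R\,e^{i\xi\cdot y-\lambda_\xi t}. \tag{10}$$

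By (9), for $r\le r_0$ we have the key identity
$$f^\xi=\Gamma(\lambda_\xi),\qquad \Gamma(z):=v\sum_{\xi'\in S}e^{i\xi'\cdot y}\,\frac{F_{\lambda_{\xi'}-z}(r)\,e^{-zt}-e^{-\lambda_{\xi'}t}}{\lambda_{\xi'}-z}. \tag{11}$$
The singularities of $\Gamma$ are removable because $F_0=1$. At $z=\lambda_\xi$, the term $\xi'=\xi$ equals $e^{i\xi\cdot y-\lambda_\xi t}(vt+f_0)$, as required. Thus $\Gamma$ is entire in $z$, and it does not depend on $\xi$.

Let
$$c_\xi=\prod_{\xi'\in S\setminus\{\xi\}}(\lambda_\xi-\lambda_{\xi'})^{-1},$$
and fix $\xi_*\in S$. By Lemma 2(2), all the $\lambda_\xi$ lie within $CR^{11}$ of $\lambda_{\xi_*}$. Hence
$$|c_{\xi_*}|\ge(CR^{11})^{-N}. \tag{12}$$
On the circle $|z-\lambda_{\xi_*}|=R^{12}$ we have $\operatorname{Re}z>0$ and $|z-\lambda_\xi|\ge R^{12}/2$. By Lemma 3(1), also $|\Gamma(z)|\le e^{CR^{12}}$ there. For $r\le r_0$ and $0\le t\le T$, the residue theorem gives
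$$\Big|\sum_{\xi\in S}c_\xi f^\xi\Big|=\Big|\frac1{2\pi i}\oint\frac{\Gamma(z)\,dz}{\prod_{\xi\in S}(z-\lambda_\xi)}\Big|\le e^{CR^{12}}(2R^{-12})^N. \tag{13}$$

Finally, we antisymmetrize over the sign changes $\sigma$ of the coordinates of $y$:
$$\binom\phi\psi=e^{-j^2t+in\theta}\,b(r)\sum_\sigma\det\sigma\sum_{\xi\in S}c_\xi\binom{e^{i\xi\cdot\sigma y-\lambda_\xi t}}{f^\xi(t,r,\sigma y)}.$$
These functions are smooth. They vanish on $\partial\Omega$, since $b(1)=0$ and they are odd and $2\pi$-periodic in each $y_i$. By (7), (10) and the evenness of $a^R$, they solve (2) with coupling $a^R$.

The frequencies $\sigma\xi$ are pairwise distinct, and $j^2+\lambda_{\xi_*}\le CR^{20}$. Therefore
$$\|\phi(T)\|_{L^2(\Omega)}\ge c\,\|b\|_{L^2(D)}\,|c_{\xi_*}|\,e^{-CR^{20}}.$$
Together with (12) and (13), this gives
$$\frac{\|\psi\|_{L^2((0,T)\times\omega)}}{\|\phi(T)\|_{L^2(\Omega)}}\le e^{CR^{20}}(C/R)^N .$$
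The right side tends to zero because $N\ge cR^{21}$. Proposition 1 is proved. ∎

### 2.5. Conclusion

For integers $T,K\ge1$, let $\mathcal U_{T,K}$ be the set of $a\in\mathcal C$ for which some solution of (2) satisfies
$$\|\phi(T)\|_{L^2(\Omega)}>K\|\psi\|_{L^2((0,T)\times\omega)}.$$
For fixed initial data, the solution depends continuously on $a\in L^\infty$, so $\mathcal U_{T,K}$ is open. It is dense by Proposition 1. For each compact interval $I\subset(r_0,r_1)$, the condition that $a>0$ on $I\times\mathbb T^{27}$ is also open and dense.

By Baire's theorem, a residual set of couplings are positive for $r_0<r<r_1$ and lie in every $\mathcal U_{T,K}$. For these, null controllability fails at every integer time, and hence at every time.

Approximate controllability is in essence the result of [4]; here is a short proof. Suppose $\psi=0$ on $(0,T)\times\omega$. By analyticity in time, this holds for all $t>0$. So the Laplace transform
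$$(z-\Delta)^{-1}\psi(0)+(z-\Delta)^{-1}a\,(z-\Delta)^{-1}\phi(0),$$
which is meromorphic in $z$, vanishes on $\omega$.

Let $E$ be an eigenprojection of $\Delta$. The coefficient of the corresponding double pole is $EaE\phi(0)$. It lies in an eigenspace and vanishes on $\omega$, so it is zero. Hence $\int a|E\phi(0)|^2=0$, and so $E\phi(0)=0$. Thus $\phi(0)=0$. The simple poles then give $\psi(0)=0$. Theorem A is proved. ∎

**Remarks.**

1. *Higher dimensions.* Take products with copies of $(0,\pi)$, and multiply the solutions by the first Dirichlet heat mode of each factor.

2. *Smooth domains.* By odd reflection, the same couplings are counterexamples on the flat manifold $D\times\mathbb T^{27}$. For large $c$, the map $(x_1,y_1)\mapsto\sqrt{2(x_1+c)}\,(\cos y_1,\sin y_1)$ embeds a bounded cylinder in the plane and preserves area. Applying such maps 27 times carries the manifold onto a bounded domain of $\mathbb R^{29}$ with analytic boundary. The Laplacian becomes $\operatorname{div}(A\nabla)$, with $A$ analytic, symmetric and positive definite.

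3. *A smooth interface cannot replace the edge in Theorem B.* Smoothness of $a_0$ was used only to make $f_0$ smooth, and $f_0\in W^{2,\infty}$ is enough. So the proof also applies to couplings $\mathbf 1_{\{r_0<r<r_1\}}+a$, with $a\geq0$ smooth and supported in a fixed smaller shell.

## 3. Proof of Theorem B and Corollary C

The notation of Section 2 is no longer in force.

The idea is that the values of $\psi$ outside an edge determine the Taylor coefficients of $\phi$ at the edge. Its qualitative form comes from the theory of corner scattering [13], where Elschner and Hu [14] use biharmonic polynomials as in Lemma 4 below. We need a quantitative form, with a loss of only $m^{Cm}$ at order $m$.

### 3.1. Polynomials vanishing to second order on two lines

For a homogeneous polynomial $u$ on $\mathbb R^2$, put $\|u\|=\max_{|z|=1}|u(z)|$.

**Lemma 4.** *Let $\ell_1,\ell_2$ be independent real linear forms on $\mathbb R^2$. Let $u,v$ be homogeneous polynomials of degree $k$ such that $\ell_1^2$ divides $u$ and $\ell_2^2$ divides $u-v$. Then*
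$$\|u\|\le C(k+1)^C\big(\|\Delta^2u\|+\|v\|\big),$$
*with $C$ independent of $k$.*

*Proof.* For $k\le3$, a polynomial of degree $k$ divisible by $\ell_1^2\ell_2^2$ is zero, so the claim follows by finite dimensionality.

Let $k\ge4$, and write $u=r^k\sum u_le^{il\theta}$, where $|l|\le k$ and $l\equiv k\pmod 2$. The operator $\Delta^2$ multiplies $u_l$ by $(k^2-l^2)((k-2)^2-l^2)$. Hence $|u_l|\le\|\Delta^2u\|$ unless $|l|\in\{k,k-2\}$.

After a rotation, the two lines have angles $0$ and $\vartheta\in(0,\pi)$. On the unit circle, $(u,\partial_\theta u)$ vanishes at $\theta=0$ and equals $(v,\partial_\theta v)$ at $\theta=\vartheta$. This is a $4\times4$ linear system for the coefficients of
$$\cos k\theta,\quad\cos(k-2)\theta,\quad\sin k\theta,\quad\sin(k-2)\theta .$$
Its entries are $O(k)$, and its right side is $O\big(k^2(\|\Delta^2u\|+\|v\|)\big)$. Its determinant is
$$\pm4\big[(k-1)^2\sin^2\vartheta-\sin^2((k-1)\vartheta)\big].$$
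This never vanishes, and its modulus tends to infinity with $k$. Cramer's rule concludes the proof. ∎

### 3.2. An elliptic estimate at the edge

Let $P=\Delta+\partial_s^2$ on $\Omega\times(-1,1)$. Fix a small complex neighbourhood $\mathcal N$ of $(x_0,0)$.

**Lemma 5.** *There are a ball $B\ni x_0$ and constants $C>0$, $\theta\in(0,1)$ with the following property. Suppose that:*

* *$\Phi$ is holomorphic on $\mathcal N$, $|\Phi|\le1$, and $(\Delta\pm\partial_s^2)\Phi=0$ for one choice of sign;*
* *$\|\Psi\|_{L^2(\Omega\times(-1,1))}\le1$ and $\|\Psi\|_{L^2(\omega\times(-1,1))}\le\varepsilon\le1$;*
* *$P\Psi=0$ on $G\times(-1,1)$, and $P\Psi=-a\Phi$ on $\mathcal N\cap\mathbb R^{d+1}$.*

*Then, for every integer $m\ge2$,*
$$\sup_B|\Phi(\cdot,0)|\le m^{Cm}\varepsilon^\theta+Ce^{-m}.$$

*Proof.* Call a quantity *small* if it is at most $C\varepsilon^\theta$, with $C$ and $\theta>0$ independent of $\Phi,\Psi,\varepsilon$. We use the standard consequence of the three-balls inequality: a harmonic function on a connected open set, bounded by $C$ in $L^2$ and small on a fixed ball, is small on each compact subset. Its holomorphic extension is then small on a complex neighbourhood of that subset.

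Choose analytic coordinates $(z,y)\in\mathbb R^2\times\mathbb R^{d-1}$ centred at $(x_0,0)$, with $s$ among the $y$ variables. Take $z_1,z_2$ to be linear combinations of $\rho_1,\rho_2$ whose differentials are orthonormal at $x_0$. Then $\rho_i=\ell_i(z)$ for independent linear forms $\ell_i$. In both operators $\Delta\pm\partial_s^2$, the terms with two $z$ derivatives reduce to $\Delta_z$ at the origin. We also write $W$ for $W\times(-1,1)$.

*Step 1: crossing the two faces.* By the linear Cauchy–Kovalevskaya theorem, there are holomorphic functions $U_1,U_2$, bounded by $C$ on a fixed neighbourhood of the origin, such that
$$PU_i=-\alpha\Phi,\qquad \ell_i^2\text{ divides }U_i .$$
Work in a real coordinate ball $Q$ around the origin, contained in this neighbourhood and in $\mathcal V\times(-1,1)$.

Since $G$ is connected and meets $\omega$, $\Psi$ is small on compact subsets of $Q\setminus\overline W$.

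Let $Q_i\subset Q$ be a ball centred on the face $\{\ell_i=0,\ \ell_{3-i}>0\}$ and disjoint from $\{\ell_{3-i}=0\}$. Since $U_i$ has zero Cauchy data on this face, $\Psi-\mathbf 1_WU_i$ is harmonic on the connected set $Q_i\cup(W\cap Q)$. It is small on a ball in $Q_i\setminus\overline W$. Hence $\Psi-U_i$ is small on compact subsets of $W\cap Q$.

It follows that $V=U_1-U_2$ is small on a ball in $W\cap Q$. But $V$ is harmonic on all of $Q$. So $V$ is small on a complex neighbourhood of the origin.

*Step 2: Taylor coefficients.* Give each $z_i$ weight 2 and each $y_i$ weight 1. Write $f_\nu$ for the part of weight $\nu$ of the Taylor series of $f$, with $f_\nu=0$ for $\nu<0$. For a polynomial $p=\sum p_{k,\gamma}(z)y^\gamma$, with $p_{k,\gamma}$ homogeneous of degree $k$, put $\|p\|=\sum\|p_{k,\gamma}\|$.

This norm is submultiplicative. By Bernstein's inequality, a first derivative has norm at most $C\nu$ on polynomials of weight $\nu$. A function bounded by $M$ on a fixed complex neighbourhood of the origin satisfies $\|f_\nu\|\le C^{\nu+1}M$.

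The operator $\Delta_z$ lowers weight by 4. Every other term in the Taylor expansion of $\Delta\pm\partial_s^2$ lowers it by at most 3. More precisely, each of these two operators has the form
$$\Delta_z+\sum_{i\ge1}P^{(i)},$$
where $P^{(i)}$ maps weight $\nu$ to weight $\nu-4+i$ with norm at most $C^i(\nu+1)^2$.

Write $U=U_1$, and put
$$X_\nu=\|U_\nu\|+\|\Phi_{\nu-4}\|,\qquad Y_\nu=\sum_{i=1}^\nu C^iX_{\nu-i},$$
where from now on subscripts denote weights. Take the part of weight $\nu-4$ of $PU=-\alpha\Phi$, and the part of weight $\nu-8$ of the equation for $\Phi$. This gives
$$\|\Delta_zU_\nu+\alpha(x_0)\Phi_{\nu-4}\|+\|\Delta_z\Phi_{\nu-4}\|\le(\nu+1)^2Y_\nu. \tag{14}$$
Therefore $\|\Delta_z^2U_\nu\|\le C(\nu+1)^4Y_\nu$.

Now $\ell_1^2$ divides $U_\nu$, and $\ell_2^2$ divides $U_\nu-V_\nu$. Lemma 4, applied to the coefficient of each $y^\gamma$, bounds $U_\nu$. Since $\alpha(x_0)\ne0$, (14) then bounds $\Phi_{\nu-4}$. We obtain
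$$X_\nu\le(\nu+2)^C\big(C^\nu\varepsilon^\theta+Y_\nu\big).$$
By induction, $X_\nu\le m^{Cm}\varepsilon^\theta$ for $\nu\le m+4$, with a larger $C$.

On the set $\{|z|\le\rho^2,\ |y|_\infty\le\rho\}$ we have $|\Phi_\nu|\le\rho^\nu\|\Phi_\nu\|$. Use the bound just proved for $\nu\le m$, and the bound $\|\Phi_\nu\|\le C^{\nu+1}$ for $\nu>m$. A sufficiently small fixed $\rho$ gives the lemma. ∎

### 3.3. Return to the heat equation

From now on $\|\cdot\|$ is the norm of $L^2(\Omega)$. We use scalar observability: for each nonempty open $B\subset\Omega$ and $0<\tau\le1$,
$$\|e^{\tau\Delta}f\|\le e^{C/\tau}\|e^{t\Delta}f\|_{L^2((0,\tau)\times B)}. \tag{15}$$
See [15] for $C^2$ domains and [16] for convex domains.

**Lemma 6.** *Let $0<\tau\le1$ and $\phi(t)=e^{t\Delta}\phi_0$. Let $\psi$ solve $\pm\partial_t\psi=\Delta\psi+a\phi$, for one choice of sign. Suppose that $\phi$ and $\psi$ are holomorphic with values in $L^2(\Omega)$, and bounded by $M$, on $\{0<\operatorname{Re}t<\tau,\ |\operatorname{Im}t|<\tau\}$. Then, for all integers $m\ge2$,*
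$$\|\phi(\tau)\|\le e^{C/\tau}\big(m^{Cm}\|\psi\|_{L^2((0,\tau)\times\omega)}+e^{-m}M\big).$$

*Proof.* Normalize $M=1$, and put $\delta=\|\psi\|_{L^2((0,\tau)\times\omega)}\le1$. Fix $t_0\in[\tau/3,2\tau/3]$. After rescaling time by $\tau$, the two-constants theorem gives
$$\|\psi(t)\|_{L^2(\omega)}\le C(\tau^{-1/2}\delta)^{\theta'}\qquad\text{for }|t-t_0|\le\tau/4,$$
with absolute constants $C$ and $\theta'\in(0,1)$.

We use the classical passage from parabolic to elliptic equations, and set
$$(\Phi,\Psi)(\cdot,s)=\sum_{k\ge0}\frac{(\mp s^2)^k}{(2k)!}\,\partial_t^k(\phi,\psi)(t_0).$$
By Cauchy's estimates, the $k$-th time derivatives have norm at most $k!(4/\tau)^k$. So the series are entire in $s$. For complex $|s|\le1$,
$$\|\Phi(\cdot,s)\|+\|\Psi(\cdot,s)\|\le e^{C/\tau},\qquad \|\Psi(\cdot,s)\|_{L^2(\omega)}\le e^{C/\tau}\delta^{\theta'}.$$
Termwise differentiation gives $P\Psi=-a\Phi$ and $(\Delta\pm\partial_s^2)\Phi=0$.

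One of $\Phi(x,s)$ and $\Phi(x,is)$ is harmonic. Hence $\Phi$ extends holomorphically to a fixed neighbourhood $\mathcal N$, with bound $e^{C/\tau}$. Lemma 5, applied to $e^{-C/\tau}(\Phi,\Psi)$, gives
$$\sup_B|\phi(t_0)|\le e^{C/\tau}\big(m^{Cm}\delta^{\theta\theta'}+e^{-m}\big).$$
By Young's inequality, $m^{Cm}\delta^{\theta\theta'}\le m^{C'm}\delta+e^{-m}$. Now apply (15) on $[\tau/3,2\tau/3]$, and use that $\|\phi(t)\|$ is nonincreasing. ∎

### 3.4. Proof of Theorem B

It suffices to treat $T\le1$. For a solution of (2), put
$$\mathcal E(t)=\|\phi(t)\|+\|\psi(t)\|,\qquad \mathcal O=\|\psi\|_{L^2((0,T)\times\omega)}.$$

Let $0\le t<t+\tau\le T$. Duhamel's formula, integrated along a segment, shows that $(\phi,\psi)(t+z)$ is holomorphic for $\operatorname{Re}z>0$ and bounded by $(1+|z|\,\|a\|_\infty)\mathcal E(t)$. So Lemma 6 bounds $\|\phi(t+\tau/2)\|$.

On $[t+\tau/2,t+\tau]$, the function $\psi$ differs from the free heat solution with the same value at $t+\tau/2$ by at most $\|a\|_\infty\|\phi(t+\tau/2)\|$. Apply (15), with the set $\omega$, to that free solution. We obtain
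$$\mathcal E(t+\tau)\le e^{C/\tau}\big(m^{Cm}\,\mathcal O+e^{-m}\,\mathcal E(t)\big)\qquad(m\ge2). \tag{16}$$

We iterate (16), as in Miller's form of the Lebeau–Robbiano method [17]. Because of the factor $m^{Cm}$, the parameters must grow more slowly than geometrically.

Fix $0<t_*\le T$. Use (16) on $[t_*/(i+1),\,t_*/i]$ with $m=2i^3$, for $i=1,2,\dots$. After $k$ steps, the remainder is at most
$$\exp\big(Ck^3/t_*-k^4/2\big)\sup_{[0,T]}\mathcal E,$$
which tends to zero. Hence
$$\mathcal E(t_*)\le\mathcal O\sum_{i\ge1}\exp\Big(\frac{Ci^3}{t_*}+Ci^3\log(2i)-\frac{i^4}2\Big)\le Ce^{C/t_*^4}\,\mathcal O. \tag{17}$$
Taking $t_*=T$ gives (3). ∎

### 3.5. Proof of Corollary C

Let $\phi(t)=e^{t\Delta}\phi_0$ and
$$\psi(t)=\int_t^Te^{(t'-t)\Delta}\,\mathbf 1_O\,\phi(t')\,dt'.$$
Then $-\partial_t\psi=\Delta\psi+\mathbf 1_O\phi$ and $\psi(T)=0$. By integration by parts, $h$ is insensitizing exactly when
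$$\int_0^T\!\!\int_\omega h\psi=-\int_0^T\!\!\int_\Omega f\psi\qquad\text{for all }\phi_0. \tag{18}$$

Let $0\le t_0<T$. Integrating along the segment from $t$ to $T$ shows that $\psi$ is holomorphic, and bounded by $C\|\phi(t_0)\|$, on $\{t_0<\operatorname{Re}t<T,\ |\operatorname{Im}t|<1\}$. So Lemma 6, with the minus sign, gives (16) for $\tau\le1$ with $\mathcal E=\|\phi\|$. Hence (17) holds for $t_*\le\min(T,1)$. Since $\|\phi\|$ is nonincreasing,
$$\|\psi(t)\|\le T\|\phi(t)\|\le Ce^{C/t^4}\|\psi\|_{L^2((0,T)\times\omega)}\qquad(0<t\le T).$$

Under the assumption on $f$, the right side of (18) is therefore a bounded linear functional of $\psi|_{(0,T)\times\omega}$. The Hahn–Banach and Riesz theorems provide $h$. ∎
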